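\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\mathfrak d}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[GEODESIC RESTRICTION OF HECKE EIGENFUNCTIONS]{SHARP GEODESIC RESTRICTION ESTIMATES FOR HECKE EIGENFUNCTIONS ON ARITHMETIC SURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $L^2$ norm of a Hecke eigenfunction on an arbitrary unit geodesic segment. On a compact arithmetic hyperbolic surface we prove the conjectured bound $O(\lambda^\eps)$, uniformly in the segment, for each form that satisfies the Ramanujan conjecture. Unconditionally, we prove this bound for all but $O(T^\eps)$ of the roughly $T^2$ forms of frequency at most $T$, and the bound $O(\lambda^{1/28+\eps})$ for every form. This improves Marshall's exponent $3/14$ and gives a power saving in the critical $L^4$ restriction estimate. On the round sphere we prove the conjectured bound for all Hecke eigenfunctions, with no hypothesis, and deduce that their $L^4$ norms are $O(\lambda^\eps)$. The main step is to replace the usual amplifier by an exact projection, obtained from the Rankin--Selberg functional equation and adapted to each scale in phase space.
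\end{abstract}

\maketitle

\section{Introduction}
Consider a compact Riemannian surface $(M,g)$ and its eigenfunctions
\[-\Delta_ge_\lambda=\lambda^2e_\lambda,\qquad \|e_\lambda\|_{L^2(M)}=1.\]
We write $\varPi$ for the set of geodesic segments of length one. Burq, G\'erard and Tzvetkov \cite{BGT} proved that
\begin{equation}\label{bgt}
\sup_{\gamma\in\varPi}\|e_\lambda\|_{L^p(\gamma)}\le C\lambda^{\frac14},\qquad 2\le p\le4,
\end{equation}
and highest weight spherical harmonics show that this cannot be improved in general.

In nonpositive curvature, Sogge and Zelditch \cite{SZ} obtained $o(\lambda^{1/4})$ for $p<4$, and Chen and Sogge \cite{CS} did so at the critical exponent $p=4$. Blair and Sogge \cite{top} gained a power of $\log\lambda$ for $p=2$. For $p=4$, Xi and Zhang \cite{XZ} gained $(\log\log\lambda)^{-1/8}$, and $(\log\lambda)^{-1/4}$ on hyperbolic surfaces. Blair \cite{Blair} extended the last gain to variable curvature. On hyperbolic surfaces the expected bound is
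\begin{equation}\label{conj}
\sup_{\gamma\in\varPi}\|e_\lambda\|_{L^2(\gamma)}\le C_\eps\lambda^\eps\qquad\text{for all }\eps>0.
\end{equation}
This would follow from the sup-norm conjecture of Iwaniec and Sarnak \cite{IS}. The exponent is best possible, since the mean of $\|e_\lambda\|^2_{L^2(\gamma)}$ over $\varPi$ is $1/{\rm Area}(M)$.

Power savings are known in the following setting. Let $B$ be an indefinite quaternion division algebra over $\mathbb Q$ of discriminant $\dd$, embedded in $M_2(\mathbb R)$. Let $\OO$ be a maximal order and $\OO(n)$ its set of elements of determinant $n$. Put $\Gamma=\OO(1)/\pm1$. We call the compact quotient $M=\Gamma\backslash\HH$ an \emph{arithmetic hyperbolic surface}. It may have cone points, and restrictions are understood on $\HH$. A \emph{Hecke--Maass form} is an eigenfunction $e_\lambda$ which also satisfies $T_ne_\lambda=\tau(n)e_\lambda$, where
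\begin{equation}\label{hecke}
T_nf(z)=|n|^{-\frac12}\sum_{\alpha\in\OO(1)\backslash\OO(n)}f(\alpha z).
\end{equation}
The Ramanujan conjecture asserts that $|\tau(p)|\le2$ for all primes $p$.

For these forms Iwaniec and Sarnak \cite{IS} proved by amplification that
\begin{equation}\label{is}
\|e_\lambda\|_{L^\infty(M)}\le C_\eps\lambda^{\frac5{12}+\eps}.
\end{equation}
Marshall \cite{Marshall} adapted their method to show that
\[\sup_{\gamma\in\varPi}\|e_\lambda\|_{L^2(\gamma)}\le C_\eps\lambda^{\frac3{14}+\eps}.\]
He reached the exponent $\frac18$ by assuming both the Ramanujan conjecture and a lower bound for averages of $|\tau(p)|$. Hou and Huang \cite{HH} recently applied amplification to microlocal Kakeya--Nikodym norms. More is known for special geodesics on the noncompact modular surface. Ghosh, Reznikov and Sarnak \cite{GRS} obtained $\lambda^\eps$ on the imaginary axis, and Abou Ali has treated closed geodesics through Waldspurger's formula.

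Our first result is uniform over all geodesics.

\begin{theorem}\label{thm1}
Let $e_\lambda$ be a Hecke--Maass form on an arithmetic hyperbolic surface $M$. If $|\tau(p)|\le2$ for all $p$, then \eqref{conj} holds. Without this hypothesis,
\begin{equation}\label{main}
\sup_{\gamma\in\varPi}\|e_\lambda\|_{L^2(\gamma)}\le C_\eps\lambda^{\frac1{28}+\eps}.
\end{equation}
The constants depend only on $M$ and $\eps$.
\end{theorem}

We do not prove \eqref{conj} unconditionally for every form. The exceptions, if any, are very rare among the roughly $T^2$ forms with $\lambda\le T$.

\begin{theorem}\label{thm2}
Let $M$ be as above and $\eps,\delta>0$. In an orthonormal basis of Hecke--Maass forms,
\[\#\Big\{e_\lambda:\ \lambda\le T,\ \ \sup_{\gamma\in\varPi}\|e_\lambda\|_{L^2(\gamma)}>\lambda^\eps\Big\}\le C_{\eps,\delta}T^\delta .\]
Moreover, for almost every $\gamma\in\varPi$, all nonconstant Hecke--Maass forms satisfy $\|e_\lambda\|_{L^2(\gamma)}\le C_{\gamma,\eps}\lambda^\eps$.
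\end{theorem}

The round sphere carries the Hecke operators of Lubotzky, Phillips and Sarnak \cite{LPS}, recalled in Section 3. There the Ramanujan bound is a theorem of Deligne, and there are no exceptions.

\begin{theorem}\label{thm3}
Every normalized nonconstant spherical harmonic on $S^2$ which is an eigenfunction of the Hecke operators satisfies \eqref{conj}.
\end{theorem}

\begin{corollary}\label{cor}
Every Hecke--Maass form on an arithmetic hyperbolic surface satisfies
\[\sup_{\gamma\in\varPi}\|e_\lambda\|_{L^4(\gamma)}\le C_\eps\lambda^{\frac14-\frac1{42}+\eps},\qquad
\|e_\lambda\|_{L^4(M)}\le C_\eps\lambda^{\frac1{56}+\eps}.\]
The bound $\|e_\lambda\|_{L^4(M)}\le C_\eps\lambda^\eps$ holds for the forms which satisfy the Ramanujan conjecture, for all but $O_{\eps,\delta}(T^\delta)$ forms with $\lambda\le T$, and for all Hecke eigenfunctions on $S^2$.
\end{corollary}

On the modular surface, Ki \cite{Ki} proved $\|e_\lambda\|_{L^4}\le C_\eps\lambda^\eps$ using the Fourier expansion in the cusp. Humphries and Khan \cite{HK} obtained the exponent $\frac3{152}$ using $L$-functions.

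The proofs reduce to showing that a microlocal lift of $e_\lambda$ has mass at most about $\theta$ in each phase space tube of width $\theta\ge\lambda^{-1/2}$. Amplification gives $\theta^{2/3}$, because $\tau(p)$ might be small for all small primes. To reach $\theta$ we use Hecke operators $T_n$ with $|n|$ up to $(\lambda\theta)^2$ to project exactly onto $e_\lambda$ within a spectral window of width $\lambda\theta^2$. With these choices only about $\theta^{-1}$ traceless parts of elements of $\OO$ survive in the pre-trace formula, whatever the geodesic.

Several ingredients come from earlier work. Tube estimates by Hecke operators go back to Bourgain and Lindenstrauss \cite{BL}, and we handle localized vectors in the spirit of Nelson and Venkatesh \cite{NV}. Separating the trace and applying the divisor bound is the counting method of \cite{HT,KNS}. Theorem \ref{thm2} uses Linnik's large sieve argument for the least nonresidue. Closest to our main estimate, Proposition \ref{prop2}, are two results on holomorphic forms proved with theta functions. Nelson \cite{Nelson} expresses mass at scale one through sums of $\tau$ along quadratic polynomials. The sup-norm bound of Khayutin, Nelson and Steiner \cite{KNS} corresponds to the scale $\lambda^{-1/2}$. The restriction problem requires all the scales in between.

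Section 2 contains the proofs of Theorems \ref{thm1} and \ref{thm2} and of the corollary, with two analytic lemmas deferred to its last subsection. Section 3 treats the sphere.

From now on $\eps>0$ is small and fixed, and $\lambda$ is large. We write $X\ll Y$ for $|X|\le CY$, and $X\lesssim Y$ for $X\ll\lambda^{C\eps}Y$ with an absolute constant in the exponent. Implied constants may depend on $M$, $\eps$ and fixed orders of differentiation. A quantity is \emph{negligible} if it is $O(\lambda^{-A})$ for every $A$. We put $\langle t\rangle=1+|t|$.

\section{Arithmetic hyperbolic surfaces}
It is convenient to write the eigenvalue as $\frac14+\lambda^2$, and to put $P=\sqrt{-\Delta-1/4}$. Matrices of negative determinant act by $z\mapsto(a\bar z+b)/(c\bar z+d)$, so \eqref{hecke} defines commuting self-adjoint operators for all $n\ne0$. Let $\{e_j\}$ be a real orthonormal basis of joint eigenfunctions, with $e_0$ constant, spectral parameters $t_j$ and Hecke eigenvalues $\tau_j(n)$.

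By the Jacquet--Langlands correspondence and multiplicity one \cite{JL}, the $e_j$ with $j\ge1$ correspond to distinct cuspidal representations $\pi_j$ of $PGL_2$ of conductor $\dd$. The $\tau_j(n)$, $n>0$, are the Hecke eigenvalues of $\pi_j$, the sign $\tau_j(-1)$ is its parity, and $\tau_j(-n)=\tau_j(-1)\tau_j(n)$. We may assume that $e_\lambda$ is one of the $e_j$, and we call its representation $\pi$.

Let $G=PSL_2(\mathbb R)$. The entries of a matrix are denoted by $a,b,c,d$, and
\[H=\begin{pmatrix}\frac12&0\\0&-\frac12\end{pmatrix},\quad
E=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
F=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
k_\varphi=\begin{pmatrix}\cos\frac\varphi2&\sin\frac\varphi2\\-\sin\frac\varphi2&\cos\frac\varphi2\end{pmatrix}.\]
The group acts on functions on $\HH$ by $g\psi=\psi\circ g^{-1}$, and on functions on $\Gamma\backslash G$ by right translation.

\subsection{A local restriction estimate}
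Put $\mu=\lambda^{1-\eps}$. A \emph{packet} is a function
\[\psi(x+iy)=\lambda^{\frac34}\mu\,y^{-i\lambda}\,\Psi(\lambda^{\frac12}x,\mu\log y),\]
where $\Psi$ may depend on $\lambda$ but stays in a bounded subset of $C_0^\infty(\mathbb R^2)$. On $\HH$, the elements $H,E,F$ act as $-x\partial_x-y\partial_y$, $-\partial_x$ and $(x^2-y^2)\partial_x+2xy\partial_y$. Therefore
\begin{equation}\label{stable}
\mu^{-1}(H-i\lambda),\quad\lambda^{-\frac12}E,\quad\lambda^{-\frac12}F\qquad\text{map packets to packets.}
\end{equation}
With $dz$ the hyperbolic area, define
\[v_\psi(g)=\int e_\lambda(gz)\psi(z)\,dz,\qquad
\widehat\psi(t,\varphi)=\int(\Im k_\varphi z)^{\frac12+it}\psi(z)\,dz.\]
The map $\psi\mapsto v_\psi$ commutes with $G$, and $T_nv_\psi=\tau(n)v_\psi$ for $n>0$. Fix a profile $\Psi_0\ge0$, even in its first variable, with $\Psi_0(0,0)>0$. We write $\psi_0$ for its packet and $v=v_{\psi_0}$.

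\begin{lemma}\label{packet}
Let $\psi$ be a packet. Then $\int|\widehat\psi(t,\varphi)|^2d\varphi\ll1$ for $\lambda/2\le t\le2\lambda$. If $\mathcal D$ is a product, possibly empty, of the operators $H-i\lambda$, $\lambda^{-1/2}E$, $\lambda^{-1/2}F$, then
\begin{equation}\label{deriv}
\|\mathcal Dv_\psi\|_{L^2(\Gamma\backslash G)}\ll1,\qquad\|\mathcal Dv_\psi\|_\infty\ll\lambda^2.
\end{equation}
Finally, $\int_{-\pi}^\pi v(gk_\varphi)\,d\varphi=c_\lambda e_\lambda(gi)$ with $|c_\lambda|\asymp\lambda^{-1/4}$.
\end{lemma}
\begin{proof}
We have $\Im k_\varphi z=y/q$, where $q=1-x\sin\varphi+(x^2+y^2-1)\sin^2\frac\varphi2$. With $X=\lambda^{1/2}x$ and $Y=\mu\log y$,
\[\widehat\psi(t,\varphi)=\lambda^{\frac14}\iint\Psi(X,Y)\,y^{-\frac12+i(t-\lambda)}q^{-\frac12-it}\,dXdY .\]
Integration by parts in $X$ gives $\widehat\psi\ll\lambda^{1/4}\langle\lambda^{1/2}\sin\varphi\rangle^{-2}$, and hence the first claim.

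By the mean value property of eigenfunctions, the last identity holds with $c_\lambda=\int\widehat\psi_0(\lambda,\varphi)d\varphi$. Fix $w$. At $\varphi=\lambda^{-1/2}w$ the double integral tends to $\iint\Psi_0e^{iwX}$. At $\varphi=\pi+\lambda^{-1/2}w$ it tends to zero, since the phase has $Y$-derivative of size $\lambda^\eps$. Dominated convergence gives $\lambda^{1/4}c_\lambda\to2\pi\int\Psi_0(0,Y)dY>0$.

The integral of $e_\lambda(gz)e_\lambda(gz')$ over $\Gamma\backslash G$ is the spherical function at ${\rm dist}(z,z')$. Its product formula \cite{Helgason} gives $\|v_\psi\|_2^2=\frac1{2\pi}\int|\widehat\psi(\lambda,\varphi)|^2d\varphi\ll1$.

Next decompose $v_\psi$ according to the spectrum $i\xi$ of $H$. The Casimir equation reads $(H+\frac12)^2+\lambda^2=-FE$. For $\xi\ge0$ we have $|(i\xi+\frac12)^2+\lambda^2|\ge\lambda|\xi-\lambda|$, so by \eqref{stable} this part of $(H-i\lambda)^kv_\psi$ has bounded norm. The part with $\xi<0$ is negligible, since there $|\xi-\lambda|\ge\lambda$, while $\|(H-i\lambda)^lv_\psi\|_2\ll\mu^l$ for all $l$. Commuting the factors $H-i\lambda$ to the left in $\mathcal D$ and using \eqref{stable} gives the $L^2$ bound. Sobolev embedding gives the other one.
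\end{proof}

For $0<\theta\le1$ set
\[U_\theta=\{g\in G:\ |a|,|d|\le10,\ |b|,|c|\le10\theta\},\qquad
\m(\theta)=\sup_{g_0\in G}\int_{g_0U_\theta}|v|^2\,dg.\]
By $\Gamma$-invariance we may always take $g_0$ in a fixed compact set. Note that $\m$ is nondecreasing and $\m(\theta)\ll1$.

\begin{lemma}\label{local}
We have
\[\sup_{\gamma\in\varPi}\|e_\lambda\|_{L^2(\gamma)}^2\lesssim1+\sup_{\lambda^{-1/2}\le\theta\le1}\theta^{-1}\m(\theta).\]
\end{lemma}
\begin{proof}
We omit negligible errors. Write $\gamma(s)=g_0e^{sH}i$, $|s|\le\frac12$. Choose $\chi\in C_0^\infty(-1,1)$ equal to one for $|s|\le\frac12$, and put $u_\varphi(s)=\chi(s)v(g_0e^{sH}k_\varphi)$. Since $k_\varphi^{-1}Hk_\varphi=\cos\varphi\,H+\frac12\sin\varphi\,(E+F)$, \eqref{deriv} gives
\[(\partial_s-i\lambda\cos\varphi)^ku_\varphi\ll\lambda^2\langle\lambda^{\frac12}\sin\varphi\rangle^k.\]
For $\varphi,\varphi'\in[0,\pi]$ we have
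\[|\cos\varphi-\cos\varphi'|\gg|\varphi-\varphi'|\,\big(|\varphi-\varphi'|+\sin\varphi+\sin\varphi'\big).\]
Thus $\int u_\varphi\overline{u_{\varphi'}}\,ds$ is negligible unless $|\varphi-\varphi'|\le\lambda^{-1/2+\eps}$. The same holds on $[-\pi,0]$. Schur's test and Lemma \ref{packet} now give
\begin{equation}\label{schur}
\|e_\lambda\|_{L^2(\gamma)}^2\lesssim\int_{-\pi}^\pi\int_{-1}^1|v(g_0e^{sH}k_\varphi)|^2\,dsd\varphi .
\end{equation}

If $f^{(k)}\ll_k\lambda^2$ on $[-1,1]$ for all $k$, then $|f(0)|^2\lesssim\int_{-1}^1|f|^2$. To see this, convolve at scale $\lambda^{-\eps}$ with a kernel having many vanishing moments. Applying this in the three directions of \eqref{deriv}, we get
\[|v(g)|^2\lesssim\int_{-1}^1|v(ge^{tH})|^2dt,\qquad\|v\|_\infty^2\lesssim\lambda\,\m(\lambda^{-\frac12}).\]
The second bound handles $|\sin\varphi|\le\lambda^{-1/2}$ in \eqref{schur}. On the range $\theta/2\le|\sin\varphi|\le\theta$, $|\varphi|\le\pi/2$, we use the first. The map $(s,\varphi,t)\mapsto e^{sH}k_\varphi e^{tH}$ is injective there, takes values in $U_\theta$, and has Jacobian a constant times $|\sin\varphi|$. So this range contributes $\lesssim\theta^{-1}\m(\theta)$. For $|\varphi|\ge\pi/2$ replace $g_0$ by $g_0k_\pi$. It remains to sum over dyadic $\theta$.
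\end{proof}

\subsection{An amplified estimate}
For $K\ge K'\ge1$, let $r(n)=r(n;K,K')$ count the $\alpha\in\OO(n)$ for which the entries of $g_0^{-1}\alpha g_0$ satisfy $|a-d|\le K$ and $|b|,|c|\le K'$.

\begin{lemma}\label{count}
For $X\ge1$, uniformly in $g_0$,
\begin{align}
\sum_{0<|n|\le X}r(n)&\ll KK'^2X^{\frac12},\label{c1}\\
\sum_{0<|n|\le X}r(n)^2&\ll K'^5\big(K^{2+\eps}+KX^{\frac12}\big),\label{c2}\\
\sum_{1\le k\le X}r(k^2)&\ll X+K^{1+\eps}K'^2.\label{c3}
\end{align}
\end{lemma}
\begin{proof}
An element $\alpha$ is determined by its trace $m\in\mathbb Z$ and by $\alpha^0=2\alpha-m$, which lies in a fixed lattice of rank three. The integer
\[D=(a-d)^2+4bc=m^2-4n\]
depends only on $\alpha^0$. Covering by unit cubes, we find $O(KK'^2)$ possible $\alpha^0$. Only $O(K'^3)$ of them have a given $D$, since $a-d$ is then confined to two intervals of length $O(K')$. For each $\alpha^0$ there are $O(X^{1/2})$ values of $m$ with $|n|\le X$. This proves \eqref{c1}, and bounds the pairs with $D_1=D_2$ in \eqref{c2}. If $D_1\ne D_2$, the equation $m_1^2-m_2^2=D_1-D_2$ has $O(K^\eps)$ solutions, and \eqref{c2} follows. Likewise $m^2-4k^2=D$ has $O(K^\eps)$ solutions if $D\neq0$. As $B$ is a division algebra, $D=0$ forces $\alpha^0=0$. This gives \eqref{c3}.
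\end{proof}

We write $R=\theta^{-1}$. Let $\mathcal P_Z$ be the set of primes in $(Z,2Z]$ which do not divide $\dd$. Since $\tau(p)^2=\tau(p^2)+1$, at least one of the following holds:
\begin{equation}\label{dich}
{\rm(I)}\ \ \sum_{p\in\mathcal P_Z}\tau(p)^2\ge\tfrac12|\mathcal P_Z|,\qquad
{\rm(II)}\ \ \sum_{p\in\mathcal P_Z}\tau(p^2)\le-\tfrac12|\mathcal P_Z|.
\end{equation}

\begin{proposition}\label{prop1}
Let $\lambda^{-1/2}\le\theta\le1$. Then $\m(\theta)\lesssim\theta^{2/3}$. If {\rm(I)} holds for some $1\le Z\le R$, then $\m(\theta)\lesssim Z^{-1}$.
\end{proposition}
\begin{proof}
We may assume that $Z$ and $R$ are large. Let $f$ be the $\Gamma$-periodization of $1_{g_0U_\theta}v$, and let $I=\int_{g_0U_\theta}|v|^2=\langle v,f\rangle$. Unfolding gives
\[|\langle T_nf,f\rangle|\le n^{-\frac12}r(n)I,\qquad r(n)=r\big(n;Cn^{\frac12},1+C'\theta n^{\frac12}\big).\]
Let $\mathcal A$ be a real combination of Hecke operators, with $\mathcal Av=Sv$ and $\mathcal A^2=\sum y_nT_n$. Then $S^2I^2\le\|v\|_2^2\|\mathcal Af\|_2^2$, so
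\begin{equation}\label{amp}
S^2I\ll\sum|y_n|n^{-\frac12}r(n).
\end{equation}

In case (I) take $\mathcal A=\sum\tau(p)T_p$, summed over $\mathcal P_Z$. Then $\mathcal A^2=S+\sum_{p,q}\tau(p)\tau(q)T_{pq}$. By Cauchy--Schwarz and \eqref{c2} with $K\asymp Z$ and $K'\asymp1$, the right side of \eqref{amp} is $\lesssim S$. Hence $I\lesssim S^{-1}\lesssim Z^{-1}$.

For the first claim take $Z=R^{2/3}$. Only case (II) remains. Let $\mathcal A=\sum T_{p^2}$, so that $\mathcal A^2=\sum_{p,q}T_{p^2q^2}+\sum_p(T_{p^2}+1)$. By \eqref{c3}, the right side of \eqref{amp} is $\lesssim Z+\theta^2Z^4=2Z$. Since $|S|\gtrsim Z$, we again get $I\lesssim Z^{-1}$.
\end{proof}

\subsection{An exact projection}
We now come to the main estimate. Assume that
\begin{equation}\label{range}
\lambda^{10\eps}\le R\le\lambda^{\frac12-10\eps},
\end{equation}
and put
\[\beta=\lambda\theta^2,\qquad N=\lambda^2\theta^2,\qquad
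\mathcal N=\{n\ne0:\ -\lambda^\eps R^2\le n\le\lambda^\eps N\}.\]

\begin{proposition}\label{prop2}
With $r(n)=r(n;\lambda^{3\eps}R,\lambda^{3\eps})$, we have
\[\int_{g_0U_\theta}|v|^2\,dg\lesssim\theta^2\sum_{n\in\mathcal N}\frac{|\tau(n)|\,r(n)}{|n|^{1/2}}.\]
\end{proposition}

The proof uses two lemmas. Define $\ell_n>0$ by $|n|\ell_n^2e^{\ell_n}=\lambda^{2\eps}R^2$.

\begin{lemma}\label{proj}
There are a number $\rho\gtrsim1$, bounded numbers $w_n$, and even functions $h_n$, holomorphic and rapidly decreasing in $|\Im t|\le1$, such that for all $j$ and $A$
\begin{equation}\label{delta}
\sum_{n\in\mathcal N}w_n\tau(n)\tau_j(n)h_n(t_j)=\rho\,1_{e_j=e_\lambda}+O\big(\lambda^{-A}\langle t_j\rangle^{-10}\big).
\end{equation}
Uniformly in $n\in\mathcal N$ we have $\int_0^\infty|h_n(t)|\,t\,dt\lesssim1$, and the part of this integral outside $[\lambda/2,2\lambda]$ is negligible. The kernel of $h_n(P)$ on $\HH$ is $O(\lambda^{-A}e^{-5\ell})$ at distances $\ell\ge\ell_n$.
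\end{lemma}

Let $\chi(g)=\chi_0(a)\chi_0(d)\chi_0(b/\theta)\chi_0(c/\theta)$, where $\chi_0\in C_0^\infty(\mathbb R)$ is even, nonnegative, and equal to one on $[-10,10]$. For $\alpha\in\OO(n)$ define
\[f_n(g)=\langle h_n(P)g\psi_0,\psi_0\rangle_{L^2(\HH)},\qquad
J(\alpha)=\int_G\chi(g_1)f_n(g_1^{-1}g_0^{-1}\alpha g_0g_1)\,dg_1.\]

\begin{lemma}\label{osc}
Let $n\in\mathcal N$. Then $J(\alpha)\lesssim\theta^2$ for $\alpha\in\OO(n)$. The sum of $|J(\alpha)|$ over those $\alpha\in\OO(n)$ which are not counted by $r(n;\lambda^{3\eps}R,\lambda^{3\eps})$ is negligible.
\end{lemma}

Both lemmas are proved in Section \ref{lemmas}. We first use them to obtain the proposition and the theorems.

\begin{proof}[Proof of Proposition \ref{prop2}]
Put $v_j(g)=\int e_j(gz)\psi_0(z)dz$. Apply $T_n$ to Selberg's pre-trace formula \cite{Iwaniec}, and integrate against $g\psi_0$ and its conjugate. This gives
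\[\sum_jh_n(t_j)\tau_j(n)|v_j(g)|^2=|n|^{-\frac12}\sum_{\alpha\in\OO(n)/\pm1}f_n(g^{-1}\alpha g).\]
Multiply by $w_n\tau(n)\chi(g_0^{-1}g)$, integrate, and sum over $n\in\mathcal N$. By \eqref{delta}, Weyl's law and $\|v_j\|_2\ll\lambda^{1/4}$, we get, up to a negligible error,
\[\rho\int\chi(g_0^{-1}g)|v(g)|^2dg=\sum_{n\in\mathcal N}\frac{w_n\tau(n)}{|n|^{1/2}}\sum_{\alpha\in\OO(n)/\pm1}J(\alpha).\]
Now apply Lemma \ref{osc}. The errors are absorbed by the term $n=1$ of the claimed bound.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}
We need two known results.

\begin{lemma}[\cite{Kim,KS,Li}]\label{eighth}
For $1\le X\le\lambda^3$ we have $\sum_{n\le X}|\tau(n)|^8\lesssim X$.
\end{lemma}

Indeed, let $\alpha_p^{\pm1}$ be the Satake parameters at $p\nmid\dd$, with $|\alpha_p|\ge1$. The Kim--Sarnak bound $|\alpha_p|\le p^{7/64}$ shows that, for $\sigma>1$,
\[\sum_{k\ge1}|\tau(p^k)|^8p^{-k\sigma}\ll|\alpha_p|^8p^{-\sigma}\ll(1+\tau(p^4)^2)p^{-\sigma}.\]
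So $\sum|\tau(n)|^8n^{-\sigma}$ is bounded by a fixed power of $\zeta(\sigma)L(\sigma,{\rm sym}^4\pi\times{\rm sym}^4\pi)$. Since $\pi$ has a Steinberg component, ${\rm sym}^4\pi$ is cuspidal \cite{Kim,KS}. By Li's theorem \cite{Li}, this $L$-value is $\lambda^{o(1)}$ at $\sigma=1+\eps$.

\begin{lemma}[\cite{TZ}]\label{sieve}
There is an absolute constant $A_0$ with the following property. Let $\mathcal F$ be a set of cuspidal representations of $PGL_3$ over $\mathbb Q$ of analytic conductor at most $Q$, with Dirichlet coefficients $a_\Pi(n)$. If $(b_n)$ is supported on integers $n\le X$ prime to their conductors, then
\[\sum_{\Pi\in\mathcal F}\Big|\sum_nb_na_\Pi(n)\Big|^2\ll_\delta(XQ)^\delta(X+Q^{A_0})\sum_n|b_n|^2.\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm1}]
Assume \eqref{range}, and let $\Sigma_X$ be the part of the sum in Proposition \ref{prop2} with $X/2<|n|\le X$. Here $X\lesssim\lambda^2/R^2$.

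Under the Ramanujan conjecture $\tau(n)\lesssim1$, so \eqref{c1} gives $\Sigma_X\lesssim R$. Thus
\begin{equation}\label{sharp}
\m(\theta)\lesssim\theta .
\end{equation}
In general, \eqref{c2} gives $\sum_{|n|\le X}r(n)^2\lesssim R^2+RX^{1/2}$. For $X\le R^2$, Cauchy--Schwarz and Lemma \ref{eighth} still give $\Sigma_X\lesssim R$. For $X\ge R^2$, H\"older's inequality and $r(n)^{8/7}\le r(n)^2$ give
\[\Sigma_X\lesssim X^{-\frac12}X^{\frac18}(RX^{\frac12})^{\frac78}\lesssim R\,(\lambda/R^2)^{\frac18}.\]
Combining this with Proposition \ref{prop1}, we obtain
\begin{equation}\label{uncond}
\theta^{-1}\m(\theta)\lesssim\min\big\{R^{\frac13},(\lambda/R^2)^{\frac18}\big\}\le\lambda^{\frac1{14}}.
\end{equation}
Since $\m$ is bounded and nondecreasing, \eqref{sharp} and \eqref{uncond} extend to $\lambda^{-1/2}\le\theta\le1$. The theorem follows from Lemma \ref{local}, because $\eps$ is arbitrary.
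\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Consider forms with $T\le\lambda\le2T$. If (I) holds for every dyadic $Z\in[T^\eps,T]$, then Proposition \ref{prop1} gives \eqref{sharp}, and so $\sup_\gamma\|e_\lambda\|_{L^2(\gamma)}\lesssim1$. It therefore suffices to count the forms satisfying (II) for one such $Z$.

Let $k$ be the least integer with $Z^k\ge T^{3A_0}$, so that $k=O_\eps(1)$. Put $\Pi={\rm sym}^2\pi$. This is cuspidal, has analytic conductor $O(T^2)$, and determines $\pi$, since $\dd$ is squarefree \cite{Ram}. The coefficient $a_\Pi(p^l)$ is a universal monic polynomial of degree $l$ in $a_\Pi(p)=\tau(p^2)$. Hence
\[\Big(\sum_{p\in\mathcal P_Z}\tau(p^2)\Big)^k=\sum_{n\le(2Z)^k}b_na_\Pi(n),\]
with $b_n$ independent of $\pi$. In a $k$-tuple of primes contributing to $b_n$, each prime not dividing $n$ occurs at least twice. So $b_n\ll Z^{(k-l)/2}$ if $n$ has $l$ prime factors, counted with multiplicity, and $\sum|b_n|^2\ll Z^k$. Under (II) the left side has size $\gg(Z/\log Z)^k$. By Lemma \ref{sieve}, this happens for $O_{\eps,\delta}(T^\delta)$ forms. The first assertion follows.

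The mean of $\|e_\lambda\|_{L^2(\gamma)}^2$ over $\varPi$ is bounded. Thus the set of $\gamma$ with $\|e_\lambda\|_{L^2(\gamma)}>\lambda^\eps$ has measure $O(\lambda^{-2\eps})$, and it is empty except for the forms just counted. These measures have a finite sum, and the Borel--Cantelli lemma gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The bound in $L^4(\gamma)$ follows by interpolating between \eqref{is} and \eqref{main}. Let $\mathcal T_\gamma$ be the tube of width $\lambda^{-1/2+\eps}$ about $\gamma$. Blair and Sogge \cite{KN} proved that on any compact surface
\[\|e_\lambda\|_{L^4(M)}^4\ll\lambda^{\frac12}\sup_{\gamma\in\varPi}\int_{\mathcal T_\gamma}|e_\lambda|^2 .\]
If $\Gamma$ has torsion we apply this on a finite cover. Foliating the tube by geodesics bounds the right side by $C\lambda^\eps\sup_\gamma\|e_\lambda\|^2_{L^2(\gamma)}$. Now use Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}.
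\end{proof}

\subsection{Proof of Lemmas}\label{lemmas}
\begin{proof}[Proof of Lemma \ref{proj}]
For $j\ge1$ let $L_j(s)=L(s,\pi\times\pi_j)$. We recall its standard properties \cite{Jacquet,IK}. At $p\mid\dd$ both representations are unramified twists of Steinberg. The local conductor is $p^2$, the local root number is $1$, and the local factor is $(1-\eta p^{-s})^{-1}(1-\eta p^{-s-1})^{-1}$ with $\eta=p\,\tau(p)\tau_j(p)=\pm1$. Thus
\[L_j(s)=\zeta(2s)\sum_{n\ge1}w_n\tau(n)\tau_j(n)n^{-s},\qquad w_n=\prod_{p\mid(n,\dd)}(1+p).\]
This function is entire if $\pi_j\ne\pi$. If $\pi_j=\pi$, it has a simple pole at $s=1$, with residue $\rho_0\gtrsim1$ by \cite{HL}. Write $\tau(-1)\tau_j(-1)=(-1)^\nu$ with $\nu\in\{0,1\}$, and $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$. Then
\[\dd^sL_j(s)\prod_{\pm,\pm}\Gamma_{\mathbb R}(s+\nu\pm i\lambda\pm it_j)\]
is invariant under $s\mapsto1-s$. By the duplication and reflection formulas, this says that
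\begin{equation}\label{fe}
L_j(1-s)=\dd^{2s-1}\big(Q_+(s,t_j)+(-1)^\nu Q_-(s,t_j)\big)L_j(s),
\end{equation}
where
\begin{gather*}
Q_\pm(s,t)=q_+(s,\lambda+t)\,q_\pm(s,\lambda-t)+q_-(s,\lambda+t)\,q_\mp(s,\lambda-t),\\
q_+(s,u)=2(2\pi)^{-2s}\Gamma(s+iu)\Gamma(s-iu)\cosh\pi u,\\
q_-(s,u)=2(2\pi)^{-2s}\Gamma(s+iu)\Gamma(s-iu)\cos\pi s .
\end{gather*}

Let $W(s)=(2s-1)e^{(s-1)^2}$. Integrate $L_j(s)W(s)N^{s-1}$ over $\Re s=2$, move the contour to $\Re s=-1$, and use \eqref{fe}. Indexing the terms with $Q_-$ by negative $n$, we get the exact identity
\begin{equation}\label{exact}
\rho_0\,1_{e_j=e_\lambda}=\sum_{n\ne0}w_n\tau(n)\tau_j(n)\big(V_n-V_n^*(t_j)\big).
\end{equation}
Here $V_n=0$ for $n<0$, and otherwise
\begin{align*}
V_n&=\frac1{2\pi i}\int_{(2)}\zeta(2s)W(s)N^{s-1}n^{-s}\,ds,\\
V_n^*(t)&=\frac1{2\pi i}\int_{(2)}\zeta(2s)W(1-s)\,\dd^{2s-1}Q_{{\rm sgn}\,n}(s,t)\,(N|n|)^{-s}\,ds .
\end{align*}
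Put $\omega(t)=e^{-(t-\lambda)^2/\beta^2}$ and
\[h_n(t)=\big(V_n-V_n^*(t)\big)\big(\omega(t)+\omega(-t)\big),\qquad\rho=\rho_0(1+\omega(-\lambda)).\]

Since $W(\frac12)=0$, we can move the contours to any line $\Re s=\sigma>0$ when $t$ is real. Taking $\sigma$ large shows that $h_n$ is entire. For $|\Im u|\le\max(0,\sigma-\frac12)$, Stirling's formula gives
\[\partial_u^kq_+(s,u)\ll e^{C|s|}\langle u\rangle^{2\sigma-1-k},\qquad
\partial_u^kq_-(s,u)\ll e^{C|s|}e^{-|u|}.\]
The factors $e^{C|s|}$ are absorbed by $W$. Recall that $\lambda^2/N=R^2$ and $\beta\le\lambda^{1-20\eps}$. For $t$ in the same strip we obtain
\begin{equation}\label{symbol}
\begin{gathered}
V_n\ll N^{-1}(N/|n|)^\sigma,\\
\partial_t^k(V_n^*\omega)(t)\ll\lambda^{-1}(R^2/|n|)^\sigma\langle t-\lambda\rangle^{2\sigma-1-k}e^{-|t-\lambda|/\beta}.
\end{gathered}
\end{equation}
When $n<0$, each term contains a factor $q_-$, and the power of $\langle t-\lambda\rangle$ can be replaced by any negative power.

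Take $\sigma$ large and use $R^2\beta^2=N$. Then the terms with $n\notin\mathcal N$ contribute only to the error in \eqref{delta}, by the trivial bound $\tau_j(n)\ll|n|$. The same is true of all terms when $j=0$. So \eqref{exact} implies \eqref{delta}. Taking $\sigma=\eps$ and using $\beta/N=\lambda^{-1}$ gives the assertions about $\int|h_n|\,t\,dt$.

Finally, let $\sigma$ be a large integer and $\ell>0$. In the Fourier integral of $tV_n^*(t)\omega(\pm t)$, shift the contour by $\sigma-\frac12$ and integrate by parts $2\sigma+2$ times. The term with $V_n$ is a Gaussian integral. This gives
\[\widehat h_n'(\ell)\ll\Big(\frac{R^2}{|n|\ell^2e^\ell}\Big)^\sigma\ell^{-2}e^{\ell/2}+\lambda^2e^{-\beta^2\ell^2/8}.\]
For $n\in\mathcal N$ we have $\lambda^{\eps/2}\beta^{-1}\ll\ell_n\le\log\lambda$. Hence $\widehat h_n'(\ell)\ll\lambda^{-A}e^{-10\ell}$ for $\ell\ge\ell_n$. The kernel at distance $\ell$ is a constant times $\int_\ell^\infty\widehat h_n'(u)(\cosh u-\cosh\ell)^{-1/2}du$, and the last assertion follows.
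\end{proof}

\begin{proof}[Proof of Lemma \ref{osc}]
By the Plancherel theorem on $\HH$ \cite{Helgason} and Lemmas \ref{packet} and \ref{proj},
\[|f_n(g)|\le\langle|h_n|(P)\psi_0,\psi_0\rangle\ll\int_0^\infty\int|h_n(t)|\,|\widehat\psi_0(t,\varphi)|^2\,d\varphi\,t\,dt\lesssim1.\]
Since $\int\chi\ll\theta^2$, we get $J(\alpha)\lesssim\theta^2$.

For the second claim, normalize matrices to have determinant $\pm1$, and let $\|g\|$ be the largest absolute value of an entry. Put
\[g_*=|n|^{-\frac12}g_0^{-1}\alpha g_0,\qquad g=g_1^{-1}g_*g_1,\qquad g_1\in{\rm supp}\,\chi .\]
There are $O(n^2K^4)$ elements $\alpha$ with $\|g_*\|\le K$. By the kernel bound in Lemma \ref{proj}, we may discard all $\alpha$ except those with
\begin{equation}\label{size}
\|g\|^2\ll e^{\ell_n}\ll1+\lambda^{2\eps}R^2/|n|\ll\lambda^{1-18\eps}.
\end{equation}
Polynomially many remain, so we can treat them one at a time. Under conjugation by $g_1$, whose diagonal entries $a_1,d_1$ have size one, the entries change by
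\begin{equation}\label{conjug}
\begin{gathered}
a-d=(1+O(\theta^2))(a_*-d_*)+O(\theta\kappa),\qquad\kappa=\max(|b_*|,|c_*|),\\
|b-d_1^2b_*|+|c-a_1^2c_*|\ll\theta|a_*-d_*|+\theta^2\kappa .
\end{gathered}
\end{equation}

\smallskip
\emph{Step 1: $f_n(g)$ is negligible unless}
\begin{equation}\label{step1}
|b|,|c|\le\lambda^{-\frac12+\eps}\|g\|.
\end{equation}
Since $\psi_0$ is invariant under $z\mapsto-\bar z$, we may assume $\det g=1$. For packets $\psi,\psi'$ put $[\psi,\psi']=\langle h_n(P)g\psi,\psi'\rangle$, which is bounded by a fixed power of $\lambda$. If $Y=g^{-1}Xg$ in the Lie algebra, then $[Y\psi,\psi']=-[\psi,X\psi']$. Write $X=X_0H+X'$ and $Y=Y_0H+Y'$, with $X',Y'$ off-diagonal. By \eqref{stable}, $\lambda(Y_0-X_0)[\psi,\psi']$ is a combination of six such brackets with coefficients $O(\Xi)$, where
\[\Xi=\mu(|X_0|+|Y_0|)+\lambda^{\frac12}(\|X'\|+\|Y'\|).\]
Iterating, we see that $f_n(g)$ is negligible unless
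\begin{equation}\label{test}
\lambda|Y_0-X_0|\le\lambda^{\eps/2}\,\Xi .
\end{equation}
The choices $X=E$, $X=F$, $Y=E$, $Y=F$ give
\[|cd|,\ |ab|,\ |ac|,\ |bd|\ll\lambda^{-\frac12+\frac\eps2}\|g\|^2.\]
If the largest entry is diagonal, \eqref{step1} follows. Otherwise $a,d=o(1)$ by \eqref{size}. For $X=H$ we then have $X_0=1$, $Y_0=2ad-1=-1+o(1)$ and $\|Y'\|\le|ac|+|bd|\ll\lambda^{1/2-17\eps}$, so \eqref{test} fails.

\smallskip
\emph{Step 2: the diagonal entries.}
If $|n|\le\lambda^{2\eps}R^2$, then \eqref{size} and \eqref{step1} show that $|n|^{1/2}g$ has diagonal entries $O(\lambda^\eps R)$ and off-diagonal entries $O(1)$. Conjugating back, we see that $\alpha$ is counted by $r(n)$.

So let $n>\lambda^{2\eps}R^2$. Then $\|g\|\ll1$ and $\ell_n\asymp\lambda^\eps Rn^{-1/2}\gg\lambda^{-1+20\eps}$. Under \eqref{step1},
\[ad=1+O(\lambda^{-1+2\eps}),\qquad\log\Im gz=-\log d^2+O(\lambda^{-1+2\eps})\quad(z\in{\rm supp}\,\psi_0).\]
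The function $\log\Im z$ is $1$-Lipschitz on $\HH$. So the kernel bound makes $f_n(g)$ negligible unless $a-d\ll\ell_n$. We may therefore assume that this bound and \eqref{step1} hold for some $g_1$. By \eqref{conjug},
\[a_*-d_*\ll\ell_n+\theta\kappa .\]
If $\kappa\le\lambda^{3\eps}n^{-1/2}$, then $\alpha$ is again counted by $r(n)$.

\smallskip
\emph{Step 3: oscillation across the tube.}
It remains to show that $J(\alpha)$ is negligible when $\kappa>\lambda^{3\eps}n^{-1/2}$. In this case
\[\theta\ell_n\ll\lambda^{-2\eps}\kappa,\qquad\Lambda:=\lambda\theta\kappa\ge\lambda^{2\eps}.\]
Suppose that $\kappa=|c_*|$; the other case is the same with $E$ and $F$ interchanged. By \eqref{conjug}, for all $g_1\in{\rm supp}\,\chi$,
\[|c|\asymp\kappa,\qquad b\ll\kappa,\qquad a-d\ll\lambda^{-2\eps}\kappa/\theta .\]
In particular $\kappa\ll\lambda^{-1/2+\eps}$ by \eqref{step1}, and $d^2-1=d(d-a)+bc\ll\kappa/\theta=o(1)$.

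We integrate over each coset $g_1e^{uE}$ separately. Here $u=O(\theta)$, and $\chi$ has bounded derivatives in the variable $u/\theta$. In $G$ we have $e^{-uE}ge^{uE}=e^{pE}e^{sH}e^{qF}$, where
\[p=\frac{au+b}{cu+d}-u,\qquad s=-2\log|cu+d|,\qquad q=\frac c{cu+d}.\]
By \eqref{stable} and the identity $e^{-qF}He^{qF}=H-qF$, for $|q|\le1$ we can write
\[f_n(e^{pE}e^{sH}e^{qF})=e^{i\lambda s}\,\Phi(\lambda^{\frac12}p,\mu s,\lambda^{\frac12}q),\]
where all derivatives of $\Phi$ are $O(\lambda^C)$ with one fixed $C$.

Now differentiate in $u/\theta$. The phase $\lambda s$ has first derivative of size $\Lambda$ and higher derivatives $O(\Lambda)$. The derivatives of $\mu s$ are $O(\lambda^{-\eps}\Lambda)$. Since $dp/du=(cu+d)^{-2}-1$, those of $\lambda^{1/2}p$ and $\lambda^{1/2}q$ are $O(\lambda^{1/2}\kappa)$, which is $O(\lambda^{-10\eps}\Lambda)$ by \eqref{range}. Thus each integration by parts gains $\lambda^{-\eps}$, and $J(\alpha)$ is negligible.
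\end{proof}

\section{The round sphere}
We use the same projection to prove Theorem \ref{thm3}. Highest weight spherical harmonics take the place of packets, and their matrix coefficients are explicit.

Let $B$ now be the rational Hamilton quaternions and $\OO$ the Hurwitz order. Identify $S^2$ with the pure unit quaternions. For odd $n>0$ put
\[T_nf(z)=\frac1{2\sqrt n}\sum_{\alpha\in1+2\OO,\ |\alpha|^2=n}f(\alpha z\alpha^{-1}).\]
In this section $\lambda$ is the degree of the joint eigenfunction $e_\lambda$.

\subsection{Some reductions}
The order $\OO$ has class number one, and $\OO^\times/\pm1\simeq(\OO/2\OO)^\times$. So $SO(3)$ is the adelic quotient of $PB^\times$ at level $1+2\OO$. The group $B_2^\times/\mathbb Q_2^\times(1+2\OO_2)$ is the octahedral group, represented by the elements of $\OO$ of norm $1$ or $2$.

By \cite{JL}, the joint eigenspaces of degree $t\ge1$ correspond to distinct cuspidal representations $\pi'$ of $PGL_2$ of weight $2t+2$, unramified outside $2$. Each eigenspace is an irreducible representation of the octahedral group. We call this its \emph{type}; it determines $\pi'_2$. By Deligne's theorem \cite{Deligne}, the eigenvalues of $e_\lambda$ satisfy $\tau(n)\ll n^\eps$.

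For $\xi\in S^2$, let $Y_{t,\xi}$ be a normalized highest weight harmonic of degree $t$ about the axis $\xi$. With $d\xi$ of total mass one, put
\[\m(\theta)=\sup_{\xi_0}\,(2\lambda+1)\int_{|\xi-\xi_0|\le\theta}|\langle e_\lambda,Y_{\lambda,\xi}\rangle|^2d\xi .\]
We claim that it suffices to prove $\m(\theta)\lesssim\theta$ in the range \eqref{range}. As before, the bound then holds for all $\theta\ge\lambda^{-1/2}$.

Let $\gamma$ be the great circle with pole $\xi_0$, and expand $e_\lambda=\sum c_mY_\lambda^m$ in the standard orthonormal basis about $\xi_0$. We have
\[|\langle Y_\lambda^m,Y_{\lambda,\xi}\rangle|^2=\binom{2\lambda}{\lambda-m}u^{\lambda-m}(1-u)^{\lambda+m},\qquad u=\tfrac14|\xi-\xi_0|^2.\]
After multiplication by $2\lambda+1$, this is a probability density in $u$ with mean $(\lambda-m+1)/(2\lambda+2)$. Distinct $m$ are orthogonal on caps about $\pm\xi_0$. So Markov's inequality gives, for integers $K\ge1$,
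\[\sum_{\lambda-|m|<K}|c_m|^2\le4\,\m\big(2\sqrt{K/\lambda}\big)\lesssim\sqrt{K/\lambda}.\]
The explicit values of the Legendre functions at zero give $|Y_\lambda^m|^2\ll(\lambda/(\lambda-|m|+1))^{1/2}$ on $\gamma$. By Parseval's identity and summation over dyadic $K$, we get $\|e_\lambda\|_{L^2(\gamma)}\lesssim1$, as claimed.

\subsection{Proof of Theorem \ref{thm3}}
Keep $R$, $\beta$, $N$ and $W$ from Section 2, and let $\pi$ correspond to $e_\lambda$. For $\pi'$ of degree $t$ and of the same type, let $L(s)$ be $L(s,\pi\times\pi')$ without its factor at $2$:
\[L(s)=(1-2^{-2s})\zeta(2s)\sum_{n\ \rm odd}\tau(n)\tau'(n)n^{-s}.\]
Its functional equation \cite{Jacquet} is
\begin{gather*}
L(1-s)=\gamma_2(s)\,q(s,\lambda+t+1)\,q(s,\lambda-t)\,L(s),\\
q(s,u)=(2\pi)^{1-2s}\frac{\Gamma(s+|u|)}{\Gamma(1-s+|u|)}.
\end{gather*}
Here $\gamma_2$ depends only on the type, and it is holomorphic and bounded on compact vertical strips in $\Re s>0$. The only pole of $L$ occurs for $\pi'=\pi$, at $s=1$, and its residue is $\rho\gtrsim1$ \cite{HL}.

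The contour shift that gave \eqref{exact} now gives
\[\rho\,1_{\pi'=\pi}=\sum_{n\ \rm odd}\tau(n)\tau'(n)h_n(t),\qquad h_n(t)=\big(V_n-V_n^*(t)\big)\omega(t).\]
We take $\omega(t)=\omega_0((t-\lambda)/\beta)$, with $\omega_0\in C_0^\infty(-1,1)$ and $\omega_0(0)=1$. Stirling's formula gives \eqref{symbol}, with differences in the integer $t$ in place of derivatives. Hence we may restrict to $n\le\lambda^\eps N$, and the polynomial
\[f_n(z)=\sum_th_n(t)(2t+1)z^{2t}\]
is $\lesssim1$ for $|z|\le1$. Summation by parts gives, for integers $\sigma\ge1$,
\[f_n(z)\ll(R^2/n)^\sigma|1-z^2|^{-2\sigma-2}+\lambda\,(\beta|1-z^2|)^{-\sigma}.\]
Since $|1-z^2|\ge|\Im z|$, it follows that
\begin{equation}\label{imz}
f_n(z)\ \text{is negligible unless}\ |\Im z|\le\lambda^\eps Rn^{-\frac12}.
\end{equation}

Write $\alpha=m+\alpha^0$, with $m$ real and $\alpha^0$ pure. With a suitable orientation, the diagonal matrix coefficient of $\alpha$ at $Y_{t,\xi}$ is $z_\alpha(\xi)^{2t}$, where
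\[z_\alpha(\xi)=\frac{m+i\,\alpha^0\cdot\xi}{|\alpha|},\qquad|z_\alpha(\xi)|^2=1-\frac{|\alpha^0\times\xi|^2}{|\alpha|^2}.\]
Compose $T_n$ with the projection onto the type of $e_\lambda$. The result is a combination of elements of norm $n$ or $2n$, with coefficients $O(n^{-1/2})$ that do not depend on $t$. Take its diagonal matrix coefficient at $Y_{t,\xi}$, multiply by $\tau(n)h_n(t)(2t+1)$, and sum over $n$ and $t$. Only the eigenspace of $e_\lambda$ survives. Let $\chi\ge0$ be a smooth cutoff at scale $\theta$, equal to one on $|\xi-\xi_0|\le\theta$. Up to a negligible error, we obtain
\begin{equation}\label{sphere}
\rho\lambda\int\chi\,|\langle e_\lambda,Y_{\lambda,\xi}\rangle|^2d\xi\lesssim\sum_{\substack{n\le\lambda^\eps N\\ n\ \rm odd}}\ \sum_{|\alpha|^2\in\{n,2n\}}\frac{|J(\alpha)|}{|\alpha|},
\end{equation}
where $J(\alpha)=\int\chi(\xi)f_n(z_\alpha(\xi))\,d\xi\lesssim\theta^2$.

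Put $\kappa=|\alpha^0\times\xi_0|/|\alpha|$, and suppose that $\kappa>C\theta|\alpha^0|/|\alpha|$ for a large constant $C$. Then $|\alpha^0\times\xi|\asymp\kappa|\alpha|$ on the support of $\chi$. If $\kappa\ge\lambda^{-1/4}$, then $z_\alpha^{2t}$ is negligible there. Otherwise $|z_\alpha|\asymp1$. In coordinates rescaled by $\theta$, the function $\log z_\alpha$ then has gradient of size $\theta\kappa$ and higher derivatives $O(\theta\kappa)$. Its real part is nonpositive, so integration by parts makes $J(\alpha)$ negligible unless $\lambda\theta\kappa\le\lambda^\eps$.

As $|\alpha|\lesssim\lambda\theta$, in every case we may assume that
\[|\alpha^0\times\xi_0|\ll\lambda^{2\eps}+\theta|\alpha^0|.\]
By \eqref{imz} we may also assume that $\alpha^0\cdot\xi\ll\lambda^\eps R$ for some $\xi\in{\rm supp}\,\chi$. Together these give $|\alpha^0|\lesssim R$ and $|\alpha^0\times\xi_0|\lesssim1$, which leaves $\lesssim R$ choices of $\alpha^0$. For each of them, the sum of $|\alpha|^{-1}$ over $m$ is $O(\log\lambda)$. So \eqref{sphere} gives $\m(\theta)\lesssim\theta^2R=\theta$, and Theorem \ref{thm3} is proved. \qed

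\end{document}
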